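\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand\RR{\mathbb{R}}
\newcommand\NN{\mathbb{N}}
\newcommand\PP{\mathbb{P}}
\newcommand\EE{\mathbb{E}}
\newcommand\eps{\varepsilon}
\newcommand\SEP{\mathsf{SEP}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\evr}{evr}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\title{Random partitions of a normed space and Dirichlet eigenvalues of its unit ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider random partitions of a finite-dimensional normed space into cells of bounded diameter, in which nearby points are rarely separated. The best possible rate of separation is called the separation modulus. A.~Naor (2024) bounded it from below by an external volume ratio, and from above by the projections of an auxiliary convex body. We determine this modulus for every normed space, up to universal constants. Its square is comparable to the largest first Dirichlet eigenvalue, on the unit ball, in an explicit family of operators with constant coefficients. We deduce that Naor's upper bound always has the right order, and we compute the modulus of an arbitrary $\ell_p$-sum from those of its terms. We also show that the volumetric lower bound can fail by the logarithm of the dimension, even when it is applied to all quotients of subspaces.
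\end{abstract}

\section{Introduction}

\subsection{Motivation}

Random partitions of metric spaces are a basic tool for approximation algorithms and metric embeddings, see e.g.\ \cite{Bar96,CCGGP98}. They also yield extension theorems for Lipschitz functions \cite{LeeNao05}. In both uses, one wants small cells and a small probability of separating two close points. We study here the best compromise between these requirements in a normed space.

Throughout, $X=(\RR^n,\|\cdot\|)$ is a normed space and $K$ is its open unit ball. The Euclidean norm is written $|\cdot|$, and $\|\cdot\|_{L^q}$ refers to Lebesgue measure. The signs $\lesssim$, $\gtrsim$ and $\asymp$ hide positive universal constants, which depend neither on the norm nor on the dimension.

\begin{defin}
A \emph{random partition} of $X$ is a jointly measurable map $\ell:\Omega\times\RR^n\to\NN$, where $(\Omega,\PP)$ is a probability space. Its \emph{cells} are the random sets $C_j=\{x\,;\,\ell(x)=j\}$. It is \emph{$\Delta$-bounded} if all its cells have diameter at most $\Delta$ in $X$. Such a partition is \emph{$\sigma$-separating} if
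\[
\PP\bigl[\ell(x)\ne\ell(y)\bigr]\le\frac{\sigma}{\Delta}\,\|x-y\|\qquad\mbox{for all }x,y\in\RR^n.
\]
The \emph{separation modulus} $\SEP(X)$ is the infimum of the numbers $\sigma$ for which such a partition exists.
\end{defin}

By homogeneity $\SEP(X)$ does not depend on $\Delta$, and we always take $\Delta=2$.

M.~Charikar, C.~Chekuri, A.~Goel, S.~Guha and S.~Plotkin \cite{CCGGP98} showed that $\SEP(\ell_p^n)\asymp n^{1/p}$ for $1\le p\le2$. A.~Naor \cite{Nao24} proved that $\SEP(\ell_p^n)\asymp\sqrt n$ for $p\ge2$, and began a systematic study of general norms. Unitarily invariant matrix norms were then treated by M.~A.~Gunes and A.~Naor \cite{GunNao25}. These evaluations rely on the symmetries of the space. Our aim is to find the order of $\SEP(X)$ for an arbitrary norm.

\subsection{Volumetric bounds}

Two geometric quantities enter the known general estimates. The first is the \emph{external volume ratio}
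\[
\evr(X)=\min\left\{\left(\frac{\vol(\mathcal E)}{\vol(K)}\right)^{1/n};\ \mathcal E\supset K\mbox{ is an ellipsoid}\right\}.
\]
The second involves the orthogonal projection $P_v$ onto $v^\perp$. We set
\[
\Pi(X)=\inf_{L}\ \sup_{\|v\|=1}\ \frac{|v|\,\vol_{n-1}(P_vL)}{\vol(L)},
\]
where $L$ runs over the origin-symmetric convex bodies contained in $\overline K$. The following result is proved in \cite{Nao24}.

\begin{thm}\label{thmNaor}
We have $\sqrt n\,\evr(X)\lesssim\SEP(X)\lesssim\Pi(X)$.
\end{thm}

The upper bound comes from a specific construction, in which random translates of $L$ are removed from the space one after the other. The lower bound comes from isoperimetry, and may also be applied to any subspace of $X$.

When the norm has enough symmetries, the two bounds agree provided that $K$ satisfies a reverse Faber--Krahn inequality. This is how Dirichlet eigenvalues are used in \cite{Nao24,GunNao25}, where they serve to estimate $\Pi(X)$ from above. For a general norm the two bounds can be far apart. To our knowledge, it was not known whether the upper one is always sharp, nor whether the lower one becomes sharp after passing to subspaces. We answer both questions.

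\subsection{Summary of the results}

For a positive semidefinite matrix $A$, we set
\[
\lambda_A(K)=\inf_{0\ne f\in H_0^1(K)}\frac{\int\langle A\nabla f,\nabla f\rangle}{\int f^2}.
\]
Functions in $H^1_0(K)$ are always extended by zero. If $A$ is invertible, $\lambda_A(K)$ is the first eigenvalue $\lambda_1(A^{-1/2}K)$ of the Dirichlet Laplacian on $A^{-1/2}K$.

\begin{defin}
Let $\mathcal A(X)$ be the convex hull of the matrices $vv^T$ with $\|v\|\le1$. We define
\[
\Lambda(X)=\sup_{A\in\mathcal A(X)}\lambda_A(K).
\]
\end{defin}

This number depends only on the isometry class of $X$. Our main result states that it determines the separation modulus.

\begin{thm}\label{thmMain}
For every finite-dimensional normed space $X$,
\[
\frac1{10}\sqrt{\Lambda(X)}\le\SEP(X)\le4\sqrt{\Lambda(X)}.
\]
\end{thm}

The inequality on the right follows a known scheme. Random partitions were built from the square of a Dirichlet ground state by G.~Kindler, R.~O'Donnell, A.~Rao and A.~Wigderson \cite{KORW08} for the flat torus, see also \cite{AloKla09}. The main point is the inequality on the left, which says that no partition does substantially better. We have not tried to optimize the constants.

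As a first consequence, translates of a single convex body always produce a nearly optimal partition.

\begin{thm}\label{thmConvex}
For every finite-dimensional normed space $X$,
\[
\frac1{28}\,\Pi(X)\le\SEP(X)\le4\,\Pi(X).
\]
\end{thm}

The eigenvalue formula is well suited to direct sums. We write $(X_1\oplus\dots\oplus X_m)_p$ for the direct sum of $X_1,\dots,X_m$, normed by the $\ell_p$-norm of $(\|x_1\|,\dots,\|x_m\|)$.

\begin{thm}\label{thmSums}
Let $1\le p\le\infty$ and $r=\min(p,2)$. For all finite-dimensional normed spaces $X_1,\dots,X_m$,
\[
\SEP\bigl((X_1\oplus\dots\oplus X_m)_p\bigr)\asymp\Bigl(\sum_{i=1}^m\SEP(X_i)^r\Bigr)^{1/r},
\]
with constants independent of $m$, $p$ and the spaces.
\end{thm}

We will also see that $\SEP(Y)\lesssim\SEP(X)$ when $Y$ is a quotient of a subspace of $X$. The lower bound of Theorem \ref{thmNaor} can thus be applied to all these spaces $Y$. This is still not enough to recover $\SEP(X)$.

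\begin{thm}\label{thmGap}
There exist normed spaces $X$ of arbitrarily large dimension $n$ such that
\[
\SEP(X)\gtrsim\log n\cdot\sqrt{\dim Y}\,\evr(Y)
\]
for every nonzero quotient $Y$ of a subspace of $X$.
\end{thm}

Section \ref{secEigen} gives a second description of $\Lambda(X)$ and the proof of Theorem \ref{thmMain}. In Section \ref{secConvex}, we turn a ground state into a convex body and obtain Theorem \ref{thmConvex}. Section \ref{secExamples} deals with symmetric norms, direct sums and quotients, and ends with the spaces of Theorem \ref{thmGap}.

\section{Comparison between partitions and eigenvalues}\label{secEigen}

\subsection{Directional energies}

For $0\ne f\in H_0^1(K)$, let
\[
E(f)=\max_{\|v\|\le1}\frac{\int(\partial_vf)^2}{\int f^2},\qquad\mbox{with }\partial_vf=\langle v,\nabla f\rangle.
\]
We first show that a single function can be efficient in all directions at once.

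\begin{prop}\label{propMinimax}
We have $\Lambda(X)=\inf E(f)$. The infimum is unchanged if we require $f\in C_c^\infty(K)$. It is also unchanged if we require $f$ to be continuous on $\RR^n$, even, log-concave, and positive in $K$.
\end{prop}

\begin{proof}
Each $A\in\mathcal A(X)$ is an average of matrices $vv^T$ with $\|v\|\le1$. Hence $\lambda_A(K)\le E(f)$ for all $f$, and $\Lambda(X)\le\inf E$.

Conversely, fix a positive definite $A_0\in\mathcal A(X)$ and $\eps\in(0,1)$. The set
\[
\mathcal A_\eps=(1-\eps)\mathcal A(X)+\eps A_0
\]
is a compact convex subset of $\mathcal A(X)$, made of positive definite matrices. For such a matrix $A$, the eigenvalue $\lambda_A(K)$ is simple. Let $f_A$ be its positive eigenfunction, normalized in $L^2$. By analytic perturbation theory, $A\mapsto\lambda_A(K)$ is smooth, with differential $B\mapsto\int\langle B\nabla f_A,\nabla f_A\rangle$.

Let $A$ maximize $\lambda_A(K)$ on $\mathcal A_\eps$. For $\|v\|\le1$, the matrix $B=(1-\eps)vv^T+\eps A_0$ belongs to $\mathcal A_\eps$, so the derivative in the direction $B-A$ is nonpositive. This gives
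\[
(1-\eps)\int(\partial_vf_A)^2\le\int\langle B\nabla f_A,\nabla f_A\rangle\le\int\langle A\nabla f_A,\nabla f_A\rangle=\lambda_A(K)\le\Lambda(X).
\]
Thus $E(f_A)\le\Lambda(X)/(1-\eps)$, and $\inf E=\Lambda(X)$.

The function $f_A$ is even by simplicity, and continuous on $\RR^n$ because $K$ is convex. It is log-concave by the theorem of H.~J.~Brascamp and E.~H.~Lieb \cite{BraLie76}, according to which the first Dirichlet eigenfunction of the Laplacian on a bounded convex domain is log-concave. Finally, $E$ is continuous for the $H^1$ norm, which gives the assertion on $C_c^\infty(K)$.
\end{proof}

\subsection{Proof of Theorem \ref{thmMain}}

The proof rests on three lemmas. The first two pass from a probability density to a random partition and back. They show that the separation modulus is governed by the $L^1$ norms of directional derivatives. The third allows us to replace these by $L^2$ norms, with no loss depending on the dimension.

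We begin with the correlated sampling construction, see \cite{KleTar02,KORW08}.

\begin{lem}\label{lemSampling}
Let $g$ be a bounded Borel probability density which vanishes outside $\overline K$ and is bounded below by a positive constant on some ball. There exists a $2$-bounded random partition such that
\[
\PP\bigl[\ell(x)\ne\ell(x+v)\bigr]\le\|g(\cdot+v)-g\|_{L^1}\qquad\mbox{for all }x,v\in\RR^n.
\]
\end{lem}

\begin{proof}
Let $(z_j,u_j,t_j)_{j\in\NN}$ be a measurable enumeration of a Poisson process with Lebesgue intensity on $\RR^n\times(0,\sup g)\times(0,\infty)$. For $x\in\RR^n$, the set
\[
S_x=\{(z,u)\,;\,0<u<g(x-z)\}
\]
has measure one. Define $\ell(x)$ as the index $j$ with the smallest $t_j$ among those satisfying $(z_j,u_j)\in S_x$.

Almost surely, this makes sense for all $x$ simultaneously. Indeed, the $t_j$ are distinct, bounded sets contain finitely many points of the process, and every nonempty open set contains at least one. We discard the exceptional event. The map $\ell$ is then jointly measurable, and $C_j\subset z_j+\overline K$.

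Among the points $(z_j,u_j)$ lying in $S_x\cup S_y$, the one with the smallest $t_j$ is uniformly distributed in this set. If it lies in $S_x\cap S_y$, then $\ell(x)=\ell(y)$. The probability of separation is therefore at most
\[
\frac{\vol(S_x\triangle S_y)}{\vol(S_x\cup S_y)}\le\vol(S_x\triangle S_y)=\int|g(x-z)-g(y-z)|\,dz.\qedhere
\]
\end{proof}

In the other direction, we record the position of a typical point inside its own cell.

\begin{lem}\label{lemAverage}
Assume that $X$ has a $2$-bounded $\sigma$-separating random partition, and let $\eps>0$. There exists a probability density $g\in C_c^\infty((2+\eps)K)$ such that
\[
\|\partial_vg\|_{L^1}\le(\sigma+\eps)\|v\|\qquad\mbox{for all }v\in\RR^n.
\]
\end{lem}

\begin{proof}
Let $Q=(0,R)^n$ and $D_j=C_j\cap Q$. If $D_j$ has positive volume, let $c_j$ be its barycenter, and otherwise let $c_j=0$. These are random variables, by Fubini's theorem. In the first case $D_j\subset c_j+2\overline K$, by convexity of the norm. Hence
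\[
g_0(w)=R^{-n}\,\EE\sum_j\mathbf 1_{D_j}(c_j+w)
\]
is a probability density which vanishes almost everywhere outside $2\overline K$. Changing variables in each term, we find
\[
\|g_0(\cdot+v)-g_0\|_{L^1}\le R^{-n}\,\EE\int\sum_j\bigl|\mathbf 1_{D_j}(x+v)-\mathbf 1_{D_j}(x)\bigr|\,dx.
\]
The last sum equals $2$ if $x$ and $x+v$ lie in $Q$ and are separated. It equals $1$ if exactly one of them lies in $Q$, and it vanishes otherwise. Since $\Delta=2$, we obtain
\[
\|g_0(\cdot+v)-g_0\|_{L^1}\le\sigma\|v\|+\frac2R\sum_{i=1}^n|v_i|.
\]
For $R$ large, the right-hand side is at most $(\sigma+\eps)\|v\|$ for all $v$. Convolution with a smooth probability density supported in $\eps K$ preserves this bound. We conclude by passing to the limit in the difference quotients.
\end{proof}

An $L^1$ bound on $\partial_vg$ gives no control on $\partial_v\sqrt g$ in $L^2$. However, S.~G.~Bobkov, G.~P.~Chistyakov and F.~G\"otze \cite{BCG14} showed that, on the line, a convolution of three densities of bounded variation has finite Fisher information. We need a directional version of this fact, which we derive from the argument behind Glaeser's inequality \cite{Gla63}.

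\begin{lem}\label{lemThree}
Let $g\in C_c^\infty(\RR^n)$ be a probability density and $f=\sqrt{g*g*g}$. Then $f$ is Lipschitz, $\int f^2=1$, and
\[
\int(\partial_vf)^2\le\frac52\,\|\partial_vg\|_{L^1}^2\qquad\mbox{for all }v\in\RR^n.
\]
\end{lem}

\begin{proof}
Consider first a nonnegative $\varphi\in C_c^\infty(\RR)$. Fix $h>0$ and set $M(x)=\max_{|t|\le h}|\varphi''(x+t)|$. At a point $x$ where $\varphi>0$, Taylor's formula in the direction of decrease gives
\[
0\le\varphi-t|\varphi'|+\tfrac12Mt^2\qquad\mbox{for }0<t\le h.
\]
If $Mh^2\ge2\varphi$, we choose $t=\sqrt{2\varphi/M}$ and get $\varphi'^2\le2M\varphi$. Otherwise we choose $t=h$ and get $|\varphi'|\le2\varphi/h$. In both cases
\begin{equation}\label{eqGlaeser}
\frac{\varphi'^2}{\varphi}\le\frac{4\varphi}{h^2}+2M.
\end{equation}
Since $M(x)\le|\varphi''(x)|+\int_{x-h}^{x+h}|\varphi'''|$, integration yields
\begin{equation}\label{eqLine}
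\int_{\{\varphi>0\}}\frac{\varphi'^2}{\varphi}\le\frac4{h^2}\int\varphi+2\int|\varphi''|+4h\int|\varphi'''|.
\end{equation}

Now let $\rho=g*g*g$, which is a probability density. Applying \eqref{eqGlaeser} on lines shows that $|\nabla\rho|^2/\rho$ is bounded on $\{\rho>0\}$. The functions $\sqrt{\rho+\delta}$, $\delta>0$, are then uniformly Lipschitz, and so $f$ is Lipschitz. Its gradient vanishes almost everywhere on $\{\rho=0\}$.

Let $v\ne0$ and $s=\|\partial_vg\|_{L^1}>0$. Putting each derivative on a different factor, we have
\[
\|\partial_v^2\rho\|_{L^1}\le s^2\qquad\mbox{and}\qquad\|\partial_v^3\rho\|_{L^1}\le s^3.
\]
We apply \eqref{eqLine} with $h=1/s$ to $t\mapsto\rho(y+tv)$, and integrate over $y\in v^\perp$. This gives
\[
4\int(\partial_vf)^2=\int_{\{\rho>0\}}\frac{(\partial_v\rho)^2}{\rho}\le4s^2+2s^2+4s^2.\qedhere
\]
\end{proof}

The two inequalities of Theorem \ref{thmMain} now follow. Let $f\in H^1_0(K)$ be continuous, with $\int f^2=1$, and let $g=f^2$. By the Cauchy--Schwarz inequality,
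\begin{equation}\label{eqCS}
\|g(\cdot+v)-g\|_{L^1}\le\|\partial_vg\|_{L^1}\le2\sqrt{E(f)}\,\|v\|.
\end{equation}
Lemma \ref{lemSampling} gives $\SEP(X)\le4\sqrt{E(f)}$, and Proposition \ref{propMinimax} gives $\SEP(X)\le4\sqrt{\Lambda(X)}$.

Conversely, let $\sigma>\SEP(X)$ and $\eps>0$. Take $g$ from Lemma \ref{lemAverage} and $f$ from Lemma \ref{lemThree}. The function $\tilde f(x)=f(3(2+\eps)x)$ is Lipschitz, with compact support in $K$. Therefore
\[
\Lambda(X)\le E(\tilde f)\le9(2+\eps)^2\cdot\frac52(\sigma+\eps)^2.
\]
Letting $\eps\to0$ and $\sigma\to\SEP(X)$, we obtain $\Lambda(X)\le90\,\SEP(X)^2$. \hfill$\square$

\section{Partitions generated by a convex body}\label{secConvex}

\subsection{The body associated with a density}

We need one convex body whose projections are small in every direction. We use a construction of K.~Ball \cite{Bal88}.

\begin{thm}\label{thmBall}
Let $g$ be an even log-concave probability density on $\RR^n$. The set
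\[
L_g=\Bigl\{x\in\RR^n\,;\ n\int_0^\infty g(tx)\,t^{n-1}dt\ge g(0)\Bigr\}
\]
is an origin-symmetric convex body, of volume $1/g(0)$.
\end{thm}

\begin{lem}\label{lemShadow}
Let $n\ge2$, and let $g\in W^{1,1}(\RR^n)$ be a continuous, even, log-concave probability density vanishing outside $K$. Then $L_g\subset\overline K$ and, for all $v\ne0$,
\[
\frac{|v|\,\vol_{n-1}(P_vL_g)}{\vol(L_g)}\le\frac e2\,\|\partial_vg\|_{L^1}.
\]
\end{lem}

\begin{proof}
Since $g\le g(0)$, we have $n\int_0^\infty g(tx)t^{n-1}dt\le g(0)\|x\|^{-n}$. This proves the inclusion.

We next recall a classical comparison of moments, see e.g.\ \cite{MilPaj89}. Let $\varphi$ be continuous, log-concave and compactly supported on $[0,\infty)$, with $\varphi(0)=1$. Define $a>0$ by
\[
(n-1)\int_0^\infty\varphi(t)\,t^{n-2}dt=(n-1)!\,a^{n-1},
\]
so that $\varphi$ and $e^{-t/a}$ have the same moment of order $n-2$. By log-concavity, $\varphi(t)-e^{-t/a}$ is nonnegative before some point $t_0$ and nonpositive after it. Integrating this difference against $(t-t_0)t^{n-2}$, we find
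\begin{equation}\label{eqMoments}
n\int_0^\infty\varphi(t)\,t^{n-1}dt\le n!\,a^n.
\end{equation}

For $y\in v^\perp$, set $G(y)=\max_{t}g(y+tv)$. This function is continuous and log-concave, with $G(0)=g(0)$. Let $x\in L_g$ with $y=P_vx\ne0$, and take $\varphi(t)=G(ty)/g(0)$. Since $G(ty)\ge g(tx)$, the left-hand side of \eqref{eqMoments} is at least $1$. Hence $a\ge(n!)^{-1/n}$, and
\[
\frac{n-1}{g(0)}\int_0^\infty G(ty)\,t^{n-2}dt=(n-1)!\,a^{n-1}\ge\frac{(n!)^{1/n}}n\ge\frac1e.
\]
In other words, the radial function $\varrho$ of $P_vL_g$ satisfies
\[
\frac{\varrho(\theta)^{n-1}}{n-1}\le\frac e{g(0)}\int_0^\infty G(t\theta)\,t^{n-2}dt
\]
for every Euclidean unit vector $\theta\in v^\perp$. Integrating in $\theta$, we get
\[
\vol_{n-1}(P_vL_g)\le e\,\vol(L_g)\int_{v^\perp}G.
\]
On the line $y+\RR v$, the function $g$ rises from $0$ to $G(y)$ and returns to $0$. Thus $\|\partial_vg\|_{L^1}\ge2|v|\int_{v^\perp}G$, and the result follows.
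\end{proof}

\subsection{Proof of Theorem \ref{thmConvex}}

For a convex body $L\subset\overline K$ and $g=\mathbf 1_L/\vol(L)$, we have
\[
\|g(\cdot+v)-g\|_{L^1}\le\frac{2\,|v|\,\vol_{n-1}(P_vL)}{\vol(L)}.
\]
Lemma \ref{lemSampling} gives $\SEP(X)\le4\,\Pi(X)$, which is the upper bound of Theorem \ref{thmNaor}.

For the converse, suppose $n\ge2$. Let $f$ be one of the log-concave functions of Proposition \ref{propMinimax}, normalized in $L^2$. We apply Lemma \ref{lemShadow} to $g=f^2$ and use \eqref{eqCS}, which gives $\Pi(X)\le e\sqrt{E(f)}$. By Proposition \ref{propMinimax} and Theorem \ref{thmMain},
\[
\Pi(X)\le e\sqrt{\Lambda(X)}\le10\,e\,\SEP(X)\le28\,\SEP(X).
\]
If $n=1$, then $\Pi(X)=1/2$ and $\Lambda(X)=\pi^2/4$, so the same inequalities hold. \hfill$\square$

\section{Examples of normed spaces}\label{secExamples}

\subsection{Spaces with enough symmetries}

We say that $X$ has \emph{enough symmetries} if its linear isometries are orthogonal maps, and if only the multiples of the identity commute with all of them. In this case the Laplacian is an optimal operator in the definition of $\Lambda(X)$.

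\begin{prop}\label{propSym}
Assume that $X$ has enough symmetries. Let $R=\max_{\|v\|\le1}|v|$, and let $K^*$ be the Euclidean ball with the same volume as $K$. Then $\Lambda(X)=R^2\lambda_1(K)/n$, and
\[
\SEP(X)\asymp\sqrt n\,\evr(X)\,\sqrt{\frac{\lambda_1(K)}{\lambda_1(K^*)}}.
\]
\end{prop}

\begin{proof}
Let $A\in\mathcal A(X)$. The average of $UAU^T$ over the isometries $U$ is $\bar A=(\tr A/n)I$, which belongs to $\mathcal A(X)$. The function $A\mapsto\lambda_A(K)$ is concave and invariant under these conjugations. Hence $\lambda_A(K)\le\lambda_{\bar A}(K)=(\tr A/n)\lambda_1(K)$. The maximum of the trace on $\mathcal A(X)$ is $R^2$, which proves the first formula.

The ellipsoid of least volume containing $K$ is unique, hence invariant, and so it is the Euclidean ball of radius $R$. Thus $K^*$ has radius $R/\evr(X)$, and $\lambda_1(K^*)\asymp n^2\evr(X)^2/R^2$. We conclude with Theorem \ref{thmMain}.
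\end{proof}

For such spaces, the reverse Faber--Krahn inequality $\lambda_1(K)\lesssim\lambda_1(K^*)$ is therefore necessary, as well as sufficient, for the volumetric lower bound to be sharp.

\subsection{Direct sums}

In view of Theorem \ref{thmMain}, the following statement implies Theorem \ref{thmSums}.

\begin{prop}\label{propSums}
Let $X=(X_1\oplus\dots\oplus X_m)_p$, $r=\min(p,2)$ and $\Lambda_i=\Lambda(X_i)$. With $S=\bigl(\sum_i\Lambda_i^{r/2}\bigr)^{1/r}$, we have
\[
\frac S{29}\le\sqrt{\Lambda(X)}\le S.
\]
\end{prop}

\begin{proof}
We denote by $K_i$ the open unit ball of $X_i$.

\emph{Upper bound.} Let $a_i=(\sqrt{\Lambda_i}/S)^{r/p}$, with $a_i=1$ if $p=\infty$. The vector $(a_i)$ has $\ell_p$-norm one, so $\prod_ia_iK_i\subset K$. Choose $f_i\in C_c^\infty(K_i)$ with $E(f_i)\le(1+\eps)\Lambda_i$, and set $f(x)=\prod_if_i(x_i/a_i)$. Since $\int f_i\nabla f_i=0$, the cross terms vanish and
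\[
\frac{\int(\partial_vf)^2}{\int f^2}\le(1+\eps)\sum_i\frac{\Lambda_i}{a_i^2}\,\|v_i\|^2.
\]
Let $\|v\|\le1$. If $p\le2$, the sum equals $S^2\sum_i\|v_i\|^2\le S^2$. If $2<p<\infty$, it equals $S^2\sum_ia_i^{p-2}\|v_i\|^2$, which is at most $S^2$ by H\"older's inequality. If $p=\infty$, it is at most $\sum_i\Lambda_i=S^2$. Thus $\Lambda(X)\le S^2$.

\emph{Lower bound.} Let $f\in C_c^\infty(K)$ with $\int f^2=1$. We now set
\[
a_i=\Bigl(\int\|x_i\|^pf^2\Bigr)^{1/p},\qquad b_i=\max\bigl\{\|\partial_vf\|_{L^2}\,;\ v\in X_i,\ \|v\|\le1\bigr\},
\]
again with $a_i=1$ if $p=\infty$. The vector $(a_i)$ has $\ell_p$-norm at most one. By Markov's inequality,
\begin{equation}\label{eqMarkov}
\int_{\{\|x_i\|\le2a_i\}}f^2\ge\frac12.
\end{equation}

Take a unit vector $v\in X_i$ and a linear form $\xi$ of norm one on $X_i$ with $\xi(v)=1$. Let $\theta(t)=\max(-2a_i,\min(t,2a_i))$. From \eqref{eqMarkov} and an integration by parts,
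\[
\frac12\le\int\theta'(\xi(x_i))\,f^2=-2\int\theta(\xi(x_i))\,f\,\partial_vf\le4a_ib_i.
\]
Hence $1/a_i\le8b_i$.

Next, let $\eta(x)=\min\bigl(1,\max(0,2-\|x_i\|/(2a_i))\bigr)$. For $v\in X_i$ with $\|v\|\le1$, we have
\[
\|\partial_v(\eta f)\|_{L^2}\le b_i+\frac1{2a_i}\le5b_i.
\]
As a function of $x_i$, the product $\eta f$ belongs to $H_0^1(4a_iK_i)$. Moreover $\int\eta^2f^2\ge1/2$, by \eqref{eqMarkov}. For $A\in\mathcal A(X_i)$, we apply the definition of $\lambda_A$ in the variable $x_i$ and integrate in the other variables. This gives
\[
\frac12\,\frac{\lambda_A(K_i)}{16a_i^2}\le25\,b_i^2.
\]
Taking the supremum over $A$, we obtain
\begin{equation}\label{eqBlock}
\sqrt{\Lambda_i}\le29\,a_ib_i.
\end{equation}

If $p\le2$, we use $b_i\le\sqrt{E(f)}$ and take the $\ell_p$-norm in \eqref{eqBlock}, which gives $S\le29\sqrt{E(f)}$. If $p\ge2$, let $v_i\in X_i$ attain $b_i$. For every choice of signs, $\sum_i\pm a_iv_i$ lies in $\overline K$. Averaging over the signs, we find $E(f)\ge\sum_ia_i^2b_i^2\ge S^2/29^2$. The result follows from Proposition \ref{propMinimax}.
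\end{proof}

Since $\Lambda(\RR)=\pi^2/4$, we recover $\SEP(\ell_p^n)\asymp n^{\max(1/p,1/2)}$. A second application gives, for all $p,q\in[1,\infty]$ and all $m,n\ge1$,
\[
\SEP\bigl(\ell_p^m(\ell_q^n)\bigr)\asymp m^{\max(1/p,1/2)}\,n^{\max(1/q,1/2)}.
\]

\subsection{Quotients}

A random partition restricts to any subspace, so the separation modulus can only decrease in passing to a subspace. For quotients, we use the eigenvalue.

\begin{prop}\label{propQuot}
If $Y$ is a nonzero quotient of $X$, then $\Lambda(Y)\le\Lambda(X)$. Consequently $\SEP(Y)\le40\,\SEP(X)$.
\end{prop}

\begin{proof}
Choose linear coordinates $x=(y,z)$ in which the quotient map is $(y,z)\mapsto y$. For $0\ne f\in C_c^\infty(K)$, the function $F(y)=\bigl(\int f(y,z)^2dz\bigr)^{1/2}$ is Lipschitz. It has compact support in the open unit ball of $Y$, and $\int F^2=\int f^2$.

Any $w$ in the closed unit ball of $Y$ is the image of some $v\in\overline K$. Derivatives in $z$ integrate to zero, so $\partial_w(F^2)=2\int f\,\partial_vf\,dz$. By the Cauchy--Schwarz inequality, $(\partial_wF)^2\le\int(\partial_vf)^2dz$ almost everywhere. Hence $E(F)\le E(f)$, and we conclude with Proposition \ref{propMinimax} and Theorem \ref{thmMain}.
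\end{proof}

\subsection{Comparison with the volumetric bound}

We finally prove Theorem \ref{thmGap}. We add up spaces which have comparable separation moduli and very different dimensions. All of them contribute to the modulus of the sum, whereas a volume ratio in dimension $k$ mainly detects those of dimension close to $k$.

Let $m\ge1$. For $1\le j\le m$, we set $d_j=2^{m+j}$ and $p_j=1+j/m$, so that $p_j\in(1,2]$ and $d_j^{1/p_j}=2^m$. We consider
\[
X=\bigl(\ell_{p_1}^{d_1}\oplus\dots\oplus\ell_{p_m}^{d_m}\bigr)_1,
\]
whose dimension $n$ is less than $2^{2m+1}$. Each term has separation modulus of order $2^m$. By Theorem \ref{thmSums},
\begin{equation}\label{eqLarge}
\SEP(X)\asymp m\,2^m\gtrsim2^m\log n.
\end{equation}
It remains to establish the following estimate.

\begin{lem}\label{lemSmall}
If $Y$ is a quotient of a subspace of $X$, of dimension $k\ge1$, then $\sqrt k\,\evr(Y)\le2e^4\,2^m$.
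\end{lem}

\begin{proof}
Let $u_j=\max(d_j/k,k/d_j)$. The $d_j$ are distinct powers of two, so $\sum_j1/u_j\le4$. For $x_j\in\RR^{d_j}$, we have $|x_j|\le\|x_j\|_{p_j}\le2^md_j^{-1/2}|x_j|$. With the Cauchy--Schwarz inequality, this gives
\[
|x|^2\le\|x\|^2\le q(x),\qquad\mbox{where }q(x)=4^{m+1}\sum_j\frac{u_j}{d_j}\,|x_j|^2.
\]
The eigenvalues of the quadratic form $q$ are the numbers
\[
\frac{4^{m+1}}k\,\max\Bigl(1,\frac k{d_j}\Bigr)^2,
\]
with multiplicities $d_j$.

Write $Y=V/W$ with $W\subset V\subset\RR^n$, and identify $Y$ with $H=V\cap W^\perp$. For $y\in H$, we have $|y|^2\le\|y\|_Y^2\le q(y)$. The unit ball of $Y$ thus lies between two ellipsoids, and
\[
\evr(Y)\le\bigl(\det q|_H\bigr)^{1/(2k)}.
\]
By the min-max principle, this determinant is at most the product of the $k$ largest eigenvalues of $q$. Therefore
\[
\evr(Y)\le\frac{2^{m+1}}{\sqrt k}\,\exp\Bigl(\sum_{d_j<k}\frac{d_j}k\log\frac k{d_j}\Bigr).
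\]
Since $t\log(1/t)\le\sqrt t$ on $(0,1)$, the last sum is at most $\sum_{i\ge0}2^{-i/2}<4$.
\end{proof}

Inequality \eqref{eqLarge} and Lemma \ref{lemSmall} prove Theorem \ref{thmGap}. We do not know whether $\log n$ is the largest possible gap.

\end{document}
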